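# Failure of uniform inviscid damping for the Couette flow with no-slip boundary conditions in 2D

Claude

*Autonomous unpublished manuscript*

**Abstract.** Small Gevrey perturbations of the Couette flow in a channel, supported away from the walls, undergo inviscid damping for the Euler equations. With Navier boundary conditions they do so uniformly in the viscosity $\nu$. We prove that this is false with the no-slip condition. In every non-analytic Gevrey class and for every small $\kappa>0$, there are data of size at most $\nu^{1/3-\kappa}$, supported in an arbitrarily thin central strip, whose solutions satisfy $t^2\|u^{(2)}(t)\|_{L^2}\ge\nu^\kappa$ at some time $t\le \nu^{-1/3}$. No force is applied and no spectral assumption is made. Hence no Gevrey regularity lowers the threshold exponent for inviscid damping below $1/3$. The instability comes from slowly decaying waves emitted by the two boundary layers, whose product resonates on the center line and starts a cascade of echoes.

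## 1. Introduction

We study perturbations $u=(u^{(1)},u^{(2)})$ of the Couette flow $(y,0)$ in the channel $\Omega=\mathbb T\times[-1,1]$ with the no-slip condition:
$$
\begin{aligned}
&\partial_tu+y\partial_xu+(u^{(2)},0)+u\cdot\nabla u-\nu\Delta u+\nabla p=0,\\
&\nabla\cdot u=0,\qquad u|_{y=\pm1}=0,\qquad u|_{t=0}=u_{\rm in}.
\end{aligned}\tag{1.1}
$$
Our data are supported away from the walls. For $0<s<1$ and $\lambda>0$ we measure them by
$$\|u_{\rm in}\|_{\mathcal G}=\|e^{\lambda|\nabla|^s}\operatorname{curl}u_{\rm in}\|_{L^2(\mathbb T\times\mathbb R)}.$$
Inviscid damping includes the estimate
$$\sup_{t\ge0}\ \langle t\rangle^2\|u^{(2)}(t)\|_{L^2}\le C\|u_{\rm in}\|_{\mathcal G},\qquad C\text{ independent of }\nu. \tag{1.2}$$

Two lines of work are closest to this paper. First, for $s>1/2$, (1.2) holds for all such data below a size independent of $\nu$ when there is no strong boundary layer. Ionescu and Jia [IJ] proved this for the Euler equations, and Bedrossian, He, Iyer and Wang [BHIW] proved it for Navier boundary conditions.

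Second, with the no-slip condition, stability is known for Sobolev data of size $\nu^{1/2}$. Chen, Li, Wei and Zhang [CLWZ] treated the Couette flow. Bedrossian, He, Iyer, Li and Wang [BHILW] treated nearby shear flows, with a logarithmic loss. A stated motivation of [BHILW] is to prepare for a no-slip theory of much larger, smoother data, like those of [BHIW].

We show that the no-slip analogue of the theorem of [BHIW] is false, already for data slightly larger than $\nu^{1/3}$.

**Theorem 1.1.** *Let $s\in(0,1)$, $\lambda>0$, $r\in(0,\frac14]$, $\kappa\in(0,\frac1{10})$ and $N\ge1$. There is $\nu_0>0$ such that for each $\nu\in(0,\nu_0)$ there exist real divergence-free data $u_{\rm in},v_{\rm in}$, supported in $\mathbb T\times(-r,r)$, and a time $t_*\in[\nu^{-1/3+\kappa},\nu^{-1/3}]$, for which the solutions $u,v$ of (1.1) have the following properties.*

1. *Smallness:*
$$\|u_{\rm in}\|_{\mathcal G}+\|v_{\rm in}\|_{\mathcal G}\le\nu^{1/3-\kappa},\qquad \|u_{\rm in}-v_{\rm in}\|_{\mathcal G}\le\nu^N.$$
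2. *Damping of $v$:*
$$\langle t\rangle^2\|v^{(2)}(t)\|_{L^2(\Omega)}\le\nu^{1/3-\kappa}\qquad(0\le t\le t_*).$$
3. *Failure of damping for $u$:*
$$t_*^2\,\|u^{(2)}(t_*)\|_{L^2(\mathbb T\times(-r,r))}\ge\nu^\kappa.$$

Taking $\kappa$ small gives a lower bound on the stability threshold.

**Corollary 1.2.** *Suppose that, for some $c>0$ and all small $\nu$, (1.2) holds for all data supported in $\mathbb T\times(-r,r)$ with $\|u_{\rm in}\|_{\mathcal G}\le c\nu^\gamma$. Then $\gamma\ge1/3$.*

**Remark 1.3.** The estimate (1.2) fails by a factor $\nu^{-1/3+2\kappa}$, and it fails in the middle of the channel. For $s>1/2$ the same data satisfy (1.2) under Navier boundary conditions, by [BHIW]. So the instability is caused by the no-slip condition. The amplitude $t^{-2}$, which we reach up to $\nu^\kappa$, is the natural limit of linear behavior: a vertical velocity of that size acting for a time $t$ moves the fluid by the spacing $1/t$ of the vorticity filaments.

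**Remark 1.4.** Stability in Corollary 1.2 means (1.2), as in [BHIW]. We do not disprove weaker statements, such as the unweighted time-integrated bounds of [CLWZ, BHILW], for larger data. However, since $N$ is arbitrary, the solution map near our data has no Hölder bound with a constant polynomial in $1/\nu$. We do not prove a matching stability theorem, and our data depend on $\nu$.

On $\mathbb T\times\mathbb R$, the threshold exponent is $0$ for Gevrey data with $s>1/2$ [BM, BMV], and at most $1/3$ for Sobolev data [MZ]. The bound $1/3$ also holds in the channel with Navier conditions [WZ]. For no-slip walls, Li, Shen and Zhang [LSZ] obtained the exponent $1/2$ for a class of monotone flows, and Bedrossian and He [BH] studied the linearized problem for data supported away from the walls. For the Euler equations, the support assumption of [IJ] was recently relaxed in [HIZ].

The closest instability result is that of Bian, Grenier, Masmoudi and Zhao [BGMZ]. They obtain an instability inside the boundary layer for Sobolev data above $\nu^{1/2}$. Their result uses a small force and a numerically supported spectral claim. Their seed has frequency $\nu^{-1/2}$ and is not small in Gevrey norms.

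Echo cascades are the source of the instability of Deng and Masmoudi [DM], and Deng and Zillinger [DZ] studied them as a linear effect near sheared waves. In those works the high frequencies that start the cascade are present in the data, which limits the regularity. Here the walls create them.

We borrow three further ideas. The use of the time delay between echoes follows Mouhot and Villani [MV]. The normal form in Section 4.3 is the classical one for secondary resonances [Ch]. Estimates like Lemma 4.2(a) appear in [WZ] and [CLM, Lemma 2.1]. Apart from standard parabolic theory, the only result we quote is Proposition 2.1.

## 2. Outline

### 2.1 Setup

Write $u=\nabla^\perp\psi=(-\partial_y\psi,\partial_x\psi)$, $\omega=\Delta\psi$, and
$$\{f,g\}=\partial_xf\,\partial_yg-\partial_yf\,\partial_xg,\qquad D=\partial_t+y\partial_x,\qquad L=D-\nu\Delta,\qquad z=x-ty.$$
The vorticity equation is $L\omega+\{\psi,\omega\}=0$. We write $f_k$ for the $k$-th Fourier mode in $x$, $\nabla_k=(ik,\partial_y)$, $\Delta_k=\partial_y^2-k^2$ and $\hat f(\xi)=\int e^{-i\xi y}f\,dy$.

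**Parameters.** Fix $s<s_1<s_2<1$. Put $\delta=\min\{\kappa/10,10^{-3}\}$, $\ell=r/2$, $\Lambda=|\log\nu|$, and
$$
\begin{gathered}
t_0=\Lambda^{2/(s+s_1)},\qquad t_1=\nu^{-1/5},\qquad T=\nu^{-1/3+\delta},\\
m=\lceil A\Lambda\rceil,\qquad K=2m,\qquad n=\lceil\theta\Lambda\rceil,\qquad \epsilon=\rho K/T,\qquad E=e^{-m}.
\end{gathered}
$$
Thus $\epsilon T$ is of order $\Lambda$ and $\nu T^3=\nu^{3\delta}$. The constants are chosen in this order:

1. $A\ge20$, large in terms of $\ell$.
2. $d=\min\{\ell/20,\delta/(100A)\}$, and $0\le b\in C_c^\infty(-d,d)$ with $b(0)=1$ and $|\hat b(\xi)|\le Ce^{-|\xi|^{s_2}}$.
3. $\theta\le1/2$ small, and then $\rho\ge1$ large.
4. The orders of several finite expansions, and finally $\nu_0$.

We translate time so that the data are given at $t_0$. Time norms are over $[t_0,T]$, or over an initial subinterval when indicated.

**Conventions.** Constants in $\lesssim$ are independent of $\nu$ and of the modes. We also use:

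- $f\lessapprox g$ if $f\lesssim\Lambda^Cg$ for some $C$ independent of $\nu$.
- $f\preceq g$ if $f\lesssim\nu^{-C}g$ with $C$ an *absolute* constant. For example, $e^{10md}\preceq1$.
- A quantity is *negligible* if it is $O(\nu^p)$, where $p$ can be made as large as desired by increasing the orders in step 4.
- A function has *modes near $k_0$* if all its modes satisfy $|k-k_0|\lesssim1$.

**Moments.** We extend vorticities by zero outside $\Omega$. For $k\neq0$, the stream function of $g_k$ always means
$$\psi_k=\Delta_k^{-1}g_k=-\frac1{2|k|}\int e^{-|k||y-y'|}g_k(y')\,dy'.\tag{2.1}$$
For $g_k$ on $[-1,1]$, the no-slip condition holds exactly when both moments
$$\mathfrak m^\pm(g_k)=\int_{-1}^1e^{-|k|(1\mp y)}g_k\,dy$$
vanish. Sources are written $F=\nabla\cdot G$, with $G=g\nabla^\perp\psi$ when $F=\{\psi,g\}$. For $k=0$, the equation $Lg=F$ stands for $(\partial_t-\nu\partial_y^2)u_0^{(1)}=-G_0^{(2)}$ with Dirichlet conditions. We write $\mathcal SF$ for the no-slip solution of $Lg=F$, $g(t_0)=0$.

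**Norms.** For a vorticity $g$ with velocity $u$ and $k\ne0$, let
$$
\begin{aligned}
Y_k&=|k|\,\|u_k\|_{L^2L^2},\\
X_k&=Y_k+|k|^{1/2}\|u_k\|_{L^\infty L^\infty}+(\nu k^2)^{1/4}\|g_k\|_{L^2L^2}+\|(1-|y|)_+^{1/2}g_k\|_{L^\infty L^2}.
\end{aligned}
$$
We also write $Y_k(\psi_k)$ for $Y_k(g)$. Let $Y_0=0$ and $X_0=\|g_0\|_{L^\infty L^2}+T^{1/2}\|u_0\|_{L^\infty L^2}$. For sources, let
$$\mathcal N_k(F)=\nu^{-1/4}|k|^{1/2}\|G_k^{(1)}\|_{L^2L^2}+\nu^{-1/2}\|G_k^{(2)}\|_{L^2L^2},$$
with the infimum over $G$ when $k\ne0$. In that case $\mathcal N_k(F)\le\nu^{-1/4}\|F_k\|_{L^2L^2}$. Finally $X^2=\sum_k\langle k\rangle^2X_k^2$, and $Y$ and $\mathcal N$ are defined likewise.

**Proposition 2.1** ([CLWZ, Proposition 6.1]). *For $\nu$ small and $k\neq0$, a no-slip solution of $Lg=F$ satisfies*
$$X_k(g)\lesssim\|g_k(t_0)\|_{H^1}+\mathcal N_k(F).\tag{2.2}$$

For $k=0$ and zero data, (2.2) follows from energy estimates for the heat equation, since $T\le\nu^{-1/2}$. None of our data has a zero mode.

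As in [CLWZ], if $g$ satisfies the no-slip condition, then
$$\mathcal N_k(\{\psi,g'\})\lesssim\nu^{-1/2}\sum_lX_l(g)X_{k-l}(g'),\qquad \mathcal N(\{\psi,g'\})\lesssim\nu^{-1/2}X(g)X(g').\tag{2.3}$$
For $G^{(2)}$, use $|u_l^{(2)}|\le(1-|y|)^{1/2}\|lu_l^{(1)}\|_{L^2}$. For $G^{(1)}$, use $\|u_l\|_{L^\infty L^\infty}\|g'_{k-l}\|_{L^2L^2}$ and $|k|\lesssim\langle l\rangle\langle k-l\rangle$. Using the latter bound for both components gives (2.3) with $\preceq$ in place of $\lesssim$, without any boundary condition.

### 2.2 The background flow

Let $M$ be a positive number times a power of $t$. A function $a(t,y)$, with $t_0\le t\le2T$, is a *symbol of size $M$* if $|(t\partial_t)^i\partial_y^{i'}a|\lessapprox M$ for all $i,i'$. It is a *transient of size $M$* if $|\partial_y^{i'}a|\lessapprox Mt^{-i}$ for all $i,i'$.

A *wave* of speed $\sigma\in\{1,0,-1\}$ and size $M$ is a sum of boundedly many terms
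$$e^{ijz+il(x-\sigma t)}a(t,y),\qquad |j|+|l|\lesssim\Lambda,\tag{2.4}$$
with $a$ a symbol of size $M$. Terms with $l\ne0$ are called *bound*. Terms with $l=0$ are called *free*, and in them we allow $a$ to be a symbol plus a transient.

Put $e_\nu(t)=e^{-\nu(t^3-t_0^3)/3}$ and $\omega^\sharp=2\epsilon e_\nu b(y)\cos z$.

**Proposition 2.2.** *There is a real field $\bar u=\nabla^\perp\bar\psi$, supported in $|y|\le2d$, with modes $|k|\le J\lesssim1$ and vorticity $\bar\omega$, such that:*

1. *$\bar u(t_0)$ has no zero mode, and $\|\bar u(t_0)\|_{\mathcal G}\le\nu^{1/3-2\delta}$.*
2. *$\mathcal E=L\bar\omega+\{\bar\psi,\bar\omega\}$ is negligible in the norm $\mathcal N$.*
3. *The following are free waves without transients, of the indicated sizes:*
$$\bar\omega:\ \epsilon,\qquad \bar\omega-\omega^\sharp\text{ and }\bar\psi_0:\ \epsilon^2,\qquad \bar\psi-\bar\psi_0:\ \epsilon t^{-2},\qquad D\bar\omega:\ \nu^{3\delta}\epsilon t^{-1}.$$

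The proof is in Appendix A. Starting at time $t_0$ makes the boundary layer of this flow negligible, at a cost $\nu^{-o(1)}$ in the Gevrey norm.

### 2.3 The two main propositions

The linearization around the background is
$$\mathcal Lg=Lg+\{\psi,\bar\omega\}+\{\bar\psi,g\}.$$
The *response* to $F$ is the no-slip solution of $\mathcal Lg=F$, $g(t_0)=0$. Let $\omega_h$ be the no-slip solution of $\mathcal L\omega_h=0$, $\omega_h(t_0)=h$. The *second variation* $\mathcal B(h,h')$ is the response to $-\{\psi_h,\omega_{h'}\}-\{\psi_{h'},\omega_h\}$. We use the two seeds
$$h^\pm=\Delta\big(e^{imx}b(y\mp\ell)\big).$$

**Proposition 2.3.** *If $A$ is large and $\theta$ is small, then for each fixed $\rho\ge1$ and all small $\nu$,*
$$X(\mathcal B(h^+,h^-))\ge\nu^{\,4A+3-\theta\log\rho}.$$

**Proposition 2.4.** *There is an absolute constant $N_0$ with the following property. Let $N'\ge N_0$, and let $h$ be a combination of the real and imaginary parts of $h^\pm$ with coefficients in $[-2,2]$. Suppose that for every $\alpha\in[-1,1]$, the solution with vorticity $\bar\omega(t_0)+\alpha\nu^{N'}h$ at time $t_0$ satisfies*
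$$\|u^{(2)}(t)\|_{L^2(|y|<r)}\le\nu^{2/3+4\delta}\qquad(t_0+T\Lambda^{-2}\le t\le T).\tag{2.5}$$
*Then $X(\mathcal B(h,h))\le\nu^{-2N'}$. Whether or not (2.5) holds, the solution with $\alpha=0$ differs from $\bar\omega$ by a term negligible in $X$.*

*Proof of Theorem 1.1.* Take $N'\ge\max\{N_0,N+2\}$ and choose $\rho$ with $\theta\log\rho>4A+4+2N'$. By polarization and the two propositions, (2.5) fails for some $h$, $\alpha$ and $t$.

Let $u_{\rm in}$ be the corresponding datum, $v_{\rm in}=\bar u(t_0)$ and $t_*=t-t_0$. The Gevrey norm of the seeds is $\lessapprox e^{\lambda m^s}=\nu^{-o(1)}$, which gives item 1. Item 2 follows from $|\bar u^{(2)}|\lessapprox\epsilon t^{-2}$. Finally $t_*^2\nu^{2/3+4\delta}\ge\nu^{7\delta}$, which gives item 3. ∎

The proof of Proposition 2.3 has three steps.

**Step A: wall waves.** The seed $h^\pm$ produces a short pulse of slip at the wall $y=\pm1$. The resulting boundary layer induces an irrotational wave in the interior. This wave travels with the wall, and its amplitude decays only like $(\nu/t)^{1/2}$.

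**Step B: resonance.** Neither wave has a critical layer in the interior. Their product has the phase $e^{im(x-t)}e^{im(x+t)}=e^{iKx}$, so it has a critical layer at $y=0$. Its amplitude is very small, but it is a power of $\nu$ that does not depend on $\rho$.

**Step C: cascade.** The background passes this wave through the modes $K-1,\dots,K-n$. Each echo gains a factor of at least $\rho$.

The usual way to deduce nonlinear instability [G] needs a mode whose growth is comparable to the fastest growth. We do not identify such a mode. Proposition 2.4 is proved instead by making $\alpha$ complex and applying the three-lines theorem repeatedly.

## 3. The Linearized Problem

All estimates in Sections 3.1–3.3 hold on every initial time interval.

### 3.1 Boundary correctors

Let $\partial_t^{-a}c=\Gamma(a)^{-1}\int_{t_0}^t(t-t')^{a-1}c(t')\,dt'$, and put
$$\mathsf k=k\nu^{1/2}\partial_t^{-1/2},\qquad \mathsf b=k\nu^{1/2}\partial_t^{-3/2}.$$

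**Lemma 3.1.** *Let $1\le k\le\Lambda^2$, $p\ge1$, and $c\in H^1_t$ with $c(t_0)=0$, on an interval ending no later than $2T$. There is a vorticity $\mathcal W^\pm c$ in mode $k$, supported in $1-d\le\pm y\le1$ and vanishing at $t_0$, with $X_k(\mathcal W^\pm c)\lesssim k^2\|c\|_{H^1}$ and*
$$L\mathcal W^\pm c=0,\qquad\mathfrak m^\pm(\mathcal W^\pm c)=c,\qquad\mathfrak m^\mp(\mathcal W^\pm c)=e^{-2k}\mathcal R^\pm c.$$
*These identities hold up to errors $O(\nu^p\|c\|_{H^1})$, in $L^2L^2$ for the first and in $H^1_t$ for the others. Here*
$$\mathcal R^\pm=e^{\mp ikt}\Big(1+2\mathsf k+\sum_{j\ge1,\ i+j\ge2}r^\pm_{ij}\,\mathsf b^i\mathsf k^j\Big)e^{\pm ikt}\tag{3.1}$$
*is a finite sum with numerical coefficients.*

*Proof.* We treat the upper wall; the lower one is symmetric. Put $\mathsf y=1-y$ and write the unknown as $e^{-ikt}w$. The equation becomes
$$(\partial_t-ik\mathsf y-\nu\partial_{\mathsf y}^2+\nu k^2)w=0.$$
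Extend $e^{ikt}c$ by reflection, and take the Laplace transform in $t-t_0$ with variable $\varsigma$, $\operatorname{Re}\varsigma=1/T$. With $\mu=(\varsigma/\nu)^{1/2}$ and $\zeta=\mu\mathsf y$, we must solve
$$(1-\partial_\zeta^2)V=(i\mathsf b\zeta-\mathsf k^2)V,\qquad \mathsf b=k\nu^{1/2}\varsigma^{-3/2},\quad\mathsf k=k/\mu.$$

We have $(1-\partial_\zeta^2)(e^{-\zeta}P)=e^{-\zeta}(2P'-P'')$, and $P\mapsto2P'-P''$ maps polynomials onto polynomials. So there is a formal solution $V=e^{-\zeta}\sum\mathsf b^i\mathsf k^jP_{ij}(\zeta)$ with $P_{00}=1$. After division by a formal series, $\int_0^\infty e^{-\mathsf k\zeta}V\,d\zeta=1$. The series $\int_0^\infty e^{\mathsf k\zeta}V\,d\zeta$ then equals $1$ at $\mathsf k=0$ and has linear part $2\mathsf k$. This is the series in (3.1).

Truncate $V$ at a high order. Multiply the transform of $e^{ikt}c$ by $\mu V(\mu\mathsf y)$, and cut off smoothly to $\mathsf y\le d$. The multiplier is holomorphic in $\operatorname{Re}\varsigma>0$, so the resulting operator is causal. We have
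$$\operatorname{Re}\mu\gtrsim|\mu|\ge(\nu T)^{-1/2},\qquad|\mathsf b|+|\mathsf k|\lesssim\Lambda^2\nu^{3\delta/2}(T|\varsigma|)^{-1/2}.$$
Hence the truncation and cutoff errors are $O(\nu^p)$, uniformly in $\varsigma$. Moreover,
$$\|\mu V\|_{L^1_{\mathsf y}}+\|\mathsf y^{1/2}\mu V\|_{L^2_{\mathsf y}}\lesssim1,\qquad\|\mu V\|_{L^2_{\mathsf y}}\lesssim\nu^{-1/4}|\varsigma|^{1/4}.$$
The bound on $X_k$ follows from (2.1), Plancherel's theorem, and the integrability of the transform of an $H^1$ function. ∎

### 3.2 Interior sources

Suppose that $Lw_k=0$ and $w_k(t_0)=0$ on an open $y$-interval. Then on each compact subinterval, for every $p$,
$$\|w_k\|_{L^\infty L^2}+\|\nabla_kw_k\|_{L^2L^2}\lesssim\nu^p\|w_k\|_{L^2L^2},\tag{3.2}$$
where the right side is taken over the larger interval. Indeed, the energy estimate with a cutoff $\chi$ bounds $\|\chi w\|_{L^\infty L^2}^2+\nu\|\nabla_k(\chi w)\|^2_{L^2L^2}$ by $C\nu\|\chi'w\|_{L^2L^2}^2$. Each repetition gains a factor $\nu T$.

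Now let $w$ solve $Lw=F$, $w(t_0)=0$, on $\mathbb T\times\mathbb R$, in mode $k$. Put $\tilde w(t,\eta)=\hat w_k(t,\eta-kt)$. Then
$$|\tilde w(t,\eta)|\le\int_{t_0}^te^{-\nu k^2[(t-t')+(t-t')^3/12]}|\tilde F(t',\eta)|\,dt',\qquad Y_k(w)\simeq\Big\|\frac{\tilde w}{\langle t-\eta/k\rangle}\Big\|_{L^2_{t,\eta}},\tag{3.3}$$
the second formula for $k\ne0$. It follows that, for $k\neq0$,
$$X_k(w)\lesssim\|F_k\|_{L^1L^2},\qquad X_k(w)\lesssim Y_k(w)+|k|^{1/2}\|w_k\|_{L^\infty L^2}.\tag{3.4}$$

**Lemma 3.2.** *(a) Let $k\ne0$ and $c^\pm(t_0)=0$. The solution of $Lg_k=0$, $g_k(t_0)=0$, $\mathfrak m^\pm(g_k)=c^\pm$ satisfies*
$$X_k(g)\lesssim\min\{e^{|k|/8},\nu^{-1}|k|^3\}\,\|c\|_{H^1}.$$

*(b) Let $F=\nabla\cdot G$ with $G$ supported in $|y|\le1/4$, and let $w$ be as above. Then for all $k$,*
$$X_k(\mathcal SF-w)\lesssim(e^{-|k|/4}+\nu)\big(Y_k(w)+\|G_k\|_{L^2L^2}\big).$$

*Proof.* By conjugation we may assume $k\ge0$.

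(a) Subtract the combination of $ke^{-k(1\mp y)}$ that has the prescribed moments, and apply (2.2). This gives the second bound, which implies the first when $k\ge\Lambda^2$.

For $k\le\Lambda^2$ we have $\|\mathcal R^\pm-1\|_{H^1\to H^1}\lessapprox\nu^{3\delta/2}$. So the system $\tilde c^\pm+e^{-2k}\mathcal R^\mp\tilde c^\mp=c^\pm$ has a solution with $\|\tilde c\|_{H^1}\lesssim\|c\|_{H^1}$. Take $\mathcal W^+\tilde c^++\mathcal W^-\tilde c^-$ with $p=3$, and remove the errors using the second bound and (2.2).

(b) Let $\chi=1$ on $|y|\le1/3$, with support in $|y|\le1/2$. By (3.2) and the energy estimate, $L(\chi w)-F$ is $O(\nu^p\|G\|_{L^2L^2})$ in $L^2L^2$. By (3.4), $(1-\chi)w$ is similarly small in $X_k$.

Write $w=\Delta_k\varphi$ and integrate by parts, using the equation for $\partial_tw$. This gives
$$\|\mathfrak m^\pm(\chi w)\|_{H^1}\lesssim k^4e^{-k/2}\big(Y_k(w)+\|G_k\|_{L^2L^2}\big).$$
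Part (a) and (2.2) finish the proof for $k\ne0$. For $k=0$, apply the cutoff to the velocity; there are no moments to correct. ∎

### 3.3 Interaction with the background

For $l\ne0$ and $\psi_l\in L^2_tH^1(\mathbb R)$, define
$$\mathcal K^\pm\psi_l=-\mathcal S\{\psi_le^{ilx},\epsilon e_\nu be^{\pm iz}\},$$
which lies in mode $k=l\pm1$. Put $\mathcal Kg=\sum_{l\ne0}(\mathcal K^++\mathcal K^-)\psi_l$.

**Lemma 3.3.** *There is $C_0\ge1$, depending only on $b,d,\delta$, such that*
$$X_k(\mathcal K^\pm\psi_l)\lesssim\Lambda\, Y_l(\psi_l),\qquad Y_k(\mathcal K^\pm\psi_l)\le C_0\,\epsilon\,(\mu+T^{1/2})\,Y_l(\psi_l).$$
*Here one may take:*

1. *$\mu=T/|l|$ in all cases;*
2. *$\mu=0$ if $k>l>0$;*
3. *$\mu=\tau$ if $\psi_l$ is supported in the last $\tau$ units of the time interval;*
4. *$\mu=TM^{-1/2}$ if $\hat\psi_l(t,\xi)$ is supported in $|(l,\xi)|\ge M$.*

*Proof.* We have $\|G\|_{L^2L^2}\lesssim\epsilon Y_l$, so by Lemma 3.2(b) we may work on $\mathbb T\times\mathbb R$. Let $j=k-l$. Then
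$$\tilde F(t,\eta)=\frac{\epsilon e_\nu}{2\pi}\int(l\zeta-j\xi)\,\hat b(\zeta)\,\tilde\psi(t,\xi)\,d\zeta,\qquad\xi=\eta-\zeta,$$
and $Y_l\simeq\|l^2\langle t-\xi/l\rangle\tilde\psi\|_{L^2_{t,\xi}}$. For $k\neq 0$, the critical times $\tau_{\rm in}=\xi/l$ and $\tau_{\rm out}=\eta/k$ satisfy
$$l\zeta-j\xi=l(\zeta-j\tau_{\rm in})=kl(\tau_{\rm out}-\tau_{\rm in}).\tag{3.5}$$
By (3.3) and Minkowski's inequality, it suffices to show that for fixed $\xi,\zeta$ the kernel
$$\frac{|\tau_{\rm out}-\tau_{\rm in}|}{\langle t-\tau_{\rm out}\rangle\langle t'-\tau_{\rm in}\rangle}\mathbf 1_{t'<t}$$
has Hilbert–Schmidt norm at most $C\langle\zeta\rangle(\mu+T^{1/2})$. In cases 1–3 this follows from
$$|\tau_{\rm out}-\tau_{\rm in}|\le2\mu+|\zeta|+|t-\tau_{\rm out}|+|t'-\tau_{\rm in}|.$$
In case 1 this inequality follows from (3.5), and in case 3 from $t-t'\le\tau$. In case 2, bound $\tau_{\rm out}-\tau_{\rm in}=(\zeta-\tau_{\rm in})/k$ from above using $t'\ge0$, and from below using $t'<t$. In case 4, proceed as in case 1 and note that the restriction $|l|\langle t'-\tau_{\rm in}\rangle\ge M$ gains a factor $(|l|/M)^{1/2}$ in the term containing $T$.

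For every $k$, the first equality in (3.5) and Cauchy–Schwarz in time give $\|w\|_{L^\infty L^2}\lesssim\epsilon T|l|^{-1}Y_l$. Together with (3.4), this bounds $X_k$ for $k\ne0$. For $k=0$ we also use $T^{1/2}\|u_0\|_{L^\infty L^2}\le T^{1/2}\|G\|_{L^1L^2}\lesssim\epsilon TY_l$. ∎

A no-slip solution of $\mathcal Lg=F$ satisfies
$$g=g^0+\mathcal Kg+\mathcal K'g+\mathcal K''g.\tag{3.6}$$
Here $g^0$ is the no-slip solution of $Lg^0=F$ with the same datum, and
$$
\begin{aligned}
\mathcal K'g&=-\mathcal S\big(u_0^{(1)}\partial_x\bar\omega+(u-u_0)\cdot\nabla(\bar\omega-\omega^\sharp)+\mathbf 1_{t>t_1}\bar u\cdot\nabla g\big),\\
\mathcal K''g&=-\mathcal S(\mathbf 1_{t\le t_1}\bar u\cdot\nabla g).
\end{aligned}
$$

**Lemma 3.4.** *We have*
$$X_k(\mathcal K'g)\le\nu^{1/40}\max_{|j|\le J}X_{k+j}(g),\qquad X(\mathcal K''g)\preceq\mathcal D:=\|g(t_0)\|_{H^2}+\mathcal N(\mathbf 1_{t\le t_1}F).$$

*Proof.* Proposition 2.2 gives
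$$|\partial_x\bar\omega|+|\nabla(\bar\omega-\omega^\sharp)|\lessapprox\epsilon,\qquad |\bar u^{(1)}|\lessapprox\epsilon/t,\qquad |\bar u^{(2)}|\lessapprox\epsilon/t^2.$$
In (2.2), the first two terms of $\mathcal K'$ therefore cost $\nu^{-1/4}\epsilon$ for $k\ne0$ and $\nu^{-1/2}\epsilon^2$ for $k=0$. For the third, take $G=\bar ug$, and use the $L^2L^2$ norm of $g$ in $G^{(1)}$ and its $L^\infty L^2$ norm in $G^{(2)}$. The cost is $\nu^{-1/2}\epsilon/t_1\lessapprox\nu^{1/30-\delta}$. This proves the first bound.

For the second, work on $[t_0,t_1]$. Let $\chi$ be an interior cutoff equal to $1$ on $|y|\le2d$, and put
$$U=\|u\|_{L^2L^2},\qquad V=\|\chi g\|_{L^\infty L^2}+\nu^{1/2}\|\nabla(\chi g)\|_{L^2L^2}.$$
The energy estimate for the velocity gives $\nu^{1/2}\|g\|_{L^2L^2}\lesssim U+\mathcal D$. In the energy estimate for $\chi g$ the transport terms vanish, and $\|u\cdot\nabla\bar\omega\|_{L^1L^2}\lessapprox\epsilon t_1^{3/2}U$. Since $\epsilon t_1^{3/2}\lessapprox\nu^{1/30-\delta}$, we get
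$$V\lesssim U+\nu^{-1/2}\mathcal D.$$

By (3.3) and $|\eta-kt'|\le|\eta-kt|+|k|t_1$, the whole-space velocity generated by $\nabla\cdot G$ has $L^2L^2$ norm $\lesssim t_1\|G\|_{L^1L^2}$. This also holds for the zero mode. Apply this to $G=\bar ug$ and to the zero mode of $G=u\bar\omega$, and apply (3.4) to the other modes of $u\cdot\nabla\bar\omega$. With Lemma 3.2(b) and (2.2), we obtain
$$U\lessapprox\mathcal D+\epsilon t_1^{3/2}U+\epsilon t_1V.$$
Hence $U+V\preceq\mathcal D$.

The same argument applies to $\partial_xg$, because its additional source $-\nabla\cdot(u\,\partial_x\bar\omega+g\,\partial_x\bar u)$ is $\preceq U+V$ in the unweighted $\ell^2$ sum of the $\mathcal N_k$. Now (2.2) bounds $\mathcal K''g$. ∎

Let $\tau_j=\min\{t_0+jc_0/\epsilon,\,T\}$, where $c_0>0$ is small in terms of $C_0$. There are $O(\Lambda)$ such times, and $\tau_1\ge t_0+T\Lambda^{-2}\ge t_1$. Write $X^{(j)},Y^{(j)}$ for the norms up to time $\tau_j$, or up to the end of the interval considered if that comes first.

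**Lemma 3.5.** *Suppose that $g=g^1+\mathcal Kg+e$, where $X(g^1)\le\mathcal D$ and $X(e)\le\nu^{\delta/2}X(g)$ on every initial subinterval. Then*
$$X^{(j)}\lesssim\mathcal D+\Lambda Y^{(j)},\qquad Y^{(j)}\le4\mathcal D+\tfrac12\sum_{1\le i<j}(j-i+1)Y^{(i)},\tag{3.7}$$
$$X(g)\lessapprox\mathcal D+\|u^{(2)}\|_{L^2L^2(|y|<r)}.\tag{3.8}$$

*Proof.* The first bound follows directly from Lemma 3.3. Next, split the input of $\mathcal K$ at the times $\tau_i$. Case 3 gives
$$Y^{(j)}(\mathcal Kg)\le\tfrac14\sum_{i\le j}(j-i+1)Y^{(i)}$$
if $c_0$ is small. Absorbing the term $i=j$ and the contribution of $e$ proves (3.7).

For (3.8), note that $\mathcal K$ depends only on $\chi\psi$, where $\chi=1$ on the support of $b$ and $\chi$ is supported in $|y|<r$. Split $\chi\psi$ at frequency $M=\Lambda^4$. Cases 1 and 4 give
$$Y(\mathcal Kg)\lesssim\Lambda^9\|u^{(2)}\|_{L^2L^2(|y|<r)}+\Lambda^{-1}Y(g),$$
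and the last term is absorbed. ∎

By induction, (3.7) gives $Y^{(j)}\le8\cdot4^j\mathcal D$. So every no-slip solution of $\mathcal Lg=F$ satisfies
$$X(g)\le\nu^{-C_\rho}\big(\|g(t_0)\|_{H^2}+\mathcal N(F)\big),\qquad X^{(1)}(g)\preceq\|g(t_0)\|_{H^2}+\mathcal N(F).\tag{3.9}$$
The exponent $C_\rho$ does not depend on the orders of the expansions. In particular, negligible sources have negligible responses.

### 3.4 Transfer between modes

We need a sharper bound than (3.9) for high modes. Put $\nabla_\nu=(\nu^{1/10}\partial_x,\nu^{3/10}\partial_y)$. Call $g$ *regular* if there is $C'$ such that, for every multi-index $\beta$ and every $d'<3d$,
$$\|\nabla_\nu^\beta g\|_{L^\infty([t_0,t_1];L^2(|y|\le d'))}\lesssim_{\beta,d'}\nu^{-C'}.$$
Waves of polynomial size are regular, and so are products and derivatives of regular functions.

**Lemma 3.6.** *Suppose that $Lg=F$ or $\mathcal Lg=F$, that $F$ and $g(t_0)$ are regular, and that $X(g)$ is bounded by a power of $1/\nu$. Then $g$ and its velocity are regular. Moreover, any regular $g$ satisfies*
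$$X_k(\mathcal K''g)\le\nu^{1/40}\max_{|j|\le J}X_{k+j}(g)+\text{negligible}.\tag{3.10}$$

*Proof.* We bound $\|\chi\nabla_\nu^\beta g\|_{L^\infty L^2}+\nu^{1/2}\|\nabla(\chi\nabla^\beta_\nu g)\|_{L^2L^2}$ on $[t_0,t_1]$ by induction on $|\beta|$. The cutoffs $\chi$ shrink at each step and equal $1$ near $|y|\le2d$.

The commutators with $y\partial_x$ and $\bar u\cdot\nabla$ are operators of order $|\beta|$ in $\nabla_\nu$. Their coefficients are $O(\nu^{1/5})$ and $\lessapprox\nu^{-3/10}\epsilon/t$, and both have bounded time integrals. The cutoff term $\nu^{1/2}\chi'\nabla_\nu^\beta g$ is controlled by the previous step, or by $X(g)$ if $\beta=0$.

By interior elliptic regularity, derivatives $\nabla_\nu^\beta u$ with $\beta\ne0$ are bounded by $\nu^{1/10}$ times quantities from the previous step. So in $\|\nabla_\nu^\beta(u\cdot\nabla\bar\omega)\|_{L^1L^2}$ those quantities carry the factor $\epsilon t_1^2\nu^{1/10}\lessapprox\nu^{1/30-\delta}$. The undifferentiated $u$ is controlled by $X(g)$. Gronwall's inequality closes the induction with one exponent $C'$.

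If $g$ is regular, splitting frequencies gives $\|\nabla_l(\chi g_l)\|_{L^2}\le\nu^{-3/10-\delta}\|\chi g_l\|_{L^2}$ up to a negligible term. Since $\|\bar u\|_{L^1L^\infty}\lessapprox\epsilon$, (3.10) follows from (3.4) and Lemma 3.2(b). ∎

Define
$$R=32C_0\rho,\qquad W(j)=\min\{R^{-j},\Lambda^{-j}\},\qquad Z_k=Y_k+\nu^{1/80}X_k.$$
Then $W(j)W(j')\le W(j+j')$. Also $W(j)$ is negligible for $j\ge n$, because $\Lambda^{-n}\le\nu^{\theta\log\Lambda}$.

**Proposition 3.7.** *Let $k_0\in\{m,K\}$ and $n\le n'\le m/4$. Suppose that the response $g$ to $F$ is regular, that $X(g)\le\nu^{-C'}$, and that*
$$Z_k(\mathcal SF)\le\mathcal DW(k-k_0)+\text{negligible}\qquad(k\ge k_0-2n').$$
*Then $Z_k(g)\lesssim\mathcal DW(k-k_0)+\text{negligible}$ for $k\ge k_0-n'$.*

*Proof.* Use (3.6), cases 1 and 2 of Lemma 3.3, Lemma 3.4 and (3.10). For $k\ge k_0-2n'\ge m/2$ they give
$$Z_k\le\mathcal DW(k-k_0)+\frac{C_0\epsilon T}kZ_{k+1}+\nu^{1/90}\max_{|j|\le J}Z_{k+j}+\nu^p.\tag{3.11}$$
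Let $k_+=\lceil8C_0\epsilon T\rceil$ and
$$\bar Z_k=\mathcal DW(k-k_0)+\nu^{-C'}\Lambda^{k_0-2n'-k}+\nu^pR^{(k_+-k)_+}.$$
For $k\ge m/2$ we have $C_0\epsilon Tk^{-1}\bar Z_{k+1}\le\bar Z_k/8$ and $\bar Z_{k+j}\le\Lambda^J\bar Z_k$. For $k<k_0-2n'$ we have $Z_k\le2\bar Z_k$.

By (3.11), the finite number $S=\sup_kZ_k/\bar Z_k$ therefore satisfies $S\le2+S/2$. For $k\ge k_0-n'$, the last two terms of $\bar Z_k$ are negligible. ∎

Sources far from the center have an exponentially small effect on it.

**Lemma 3.8.** *Let $F$ and $c^\pm$ have modes near $k_0\in\{m,K\}$ and norms $\preceq1$. Suppose that $c^\pm(t_0)=0$ and that $F$ is supported in $|y|\ge a$, where $\ell/2\le a\le1$. Let $g$ solve $Lg=F$, $g(t_0)=0$, with moments $c^\pm$. Then $g$ has modes near $k_0$ and is negligible in $|y|\le a-2d$. In that region, up to negligible terms,*
$$\|u_k(\cdot,y)\|_{L^2_t}\preceq e^{k_0|y|}\mathcal D,\qquad\mathcal D=e^{-k_0a}\mathcal N(F)+e^{-k_0}\|c\|_{H^1}.$$
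*Moreover, $\mathcal Lg-F$ is regular and $\mathcal N(\mathcal Lg-F)\preceq\mathcal D+\text{negligible}$.*

*Proof.* Treat $F$ and $c$ separately, with $a=1$ for $c$. Bound $g$ by (2.2) or Lemma 3.2(a), localize it by (3.2), and use the decay of the kernel in (2.1). The last claim follows from Lemma 3.6, since $\mathcal Lg-F=u\cdot\nabla\bar\omega+\bar u\cdot\nabla g$ is supported in $|y|\le2d$. ∎

## 4. The Second Variation

### 4.1 Non-resonant and resonant waves

Terms of the form (2.4) obey three rules.

**(W1)** If $j+l\ne0$ and $a$ is supported in $|y|\le1/4$, then $\Delta^{-1}$ preserves the phase. It multiplies the size by $t^{-2}$ if $j\ne0$, and by $1$ if $j=0$. Indeed, it multiplies $\hat a$ by $-((j+l)^2+(\xi-jt)^2)^{-1}$, and $|jt|\lesssim\langle\xi\rangle\langle\xi-jt\rangle$.

**(W2)** In the bracket of two terms of sizes $M,M'$, the phases multiply. The size is $tMM'$, and it is $MM'$ if $lj'=l'j$. A transient times a bound term is a free transient, because $e^{il(x-\sigma t)}=e^{ilz}e^{ilt(y-\sigma)}$.

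**(W3)** On free terms, let $D^{-1}$ integrate the amplitude from $t_0$. For constant $M$, it sends size $M$ to size $TM$, and size $Mt^{-2}$ to size $M$. It sends a transient to a time-independent symbol plus a transient.

On bound terms of speed $\sigma=\pm1$ in $|y|\le1/2$, let $D^{-1}$ replace $a$ by
$$-\int_0^\infty e^{il(y-\sigma)t'}(\chi_Ta)(t+t',y)\,dt',$$
where $\chi_T$ is a cutoff at scale $T$ that equals $1$ for $t\le T$ and vanishes near $2T$. Repeated integration by parts shows that this is a symbol of size $M$. For $t\le T$ it inverts $D$ and equals $a/(il(y-\sigma))$ plus a symbol of size $M/t$.

Write $\mathcal L=D+\mathcal P$, so that $\mathcal Pw=-\nu\Delta w+\{\Delta^{-1}w,\bar\omega\}+\{\bar\psi,w\}$. Rules (W1) and (W2) give the following for a bound wave $w$ of any speed:
$$\begin{gathered}\text{if its terms with }j\ne0\text{ have size }M\text{ and those with }j=0\text{ have size }\epsilon M/t,\\ \text{then }\mathcal Pw\text{ has size }\nu^{3\delta}M/t.\end{gathered}\tag{4.1}$$

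**Lemma 4.1.** *Let $F$ be a wave of speed $1$ or $-1$, and let $h$ be the value of a wave at $t_0$. Suppose both have constant size $M\preceq1$, modes near $k_0\in\{m,K\}$, and support in $|y|\le1/4$. Then there is a wave $w$ of the same speed, of size $TM$ and with modes near $k_0$, such that $w(t_0)=h$ and $\mathcal Lw-F$ is negligible.*

*The $y$-support of $w$ lies in the union of those of $F$, $h$ and $\bar u$. If $F$ is bound, with one index $l$ and size $M(t)$, then the bound part of $w$ has the same index and size $M(t)$.*

*Proof.* For the bound part of $F$, take a long partial sum of $\sum_i(-D^{-1}\mathcal P)^iD^{-1}F$. The operator $D^{-1}\mathcal P$ multiplies the size of a term with $j\ne0$ by $\nu T^2+\epsilon$. A term with $j=0$ produces terms with $j\ne0$ and a factor $\epsilon T\lessapprox1$, and terms with $j=0$ and a factor $\nu+\epsilon^2$. So every two steps gain a fixed power of $\nu$.

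The value of this sum at $t_0$ is also the value of a free wave of the same size, because $t_0\lessapprox1$. It remains to solve a problem with a free source and a free datum. For this use the same series, adding the datum to the amplitude of its first term. On free terms, $D^{-1}\mathcal P$ gains the factor $\nu T^3+\epsilon+\epsilon^2T\lessapprox\nu^{3\delta}$. ∎

Waves of speed $0$ cannot be removed in this way. They produce echoes.

**Lemma 4.2.** *Let $m\le l\le K$, $|j|\lesssim1$ and $k=l+j$. Let $F=e^{ilx+ijz}P(t,y)$, with $P$ supported in $|y|\le2d$. The following hold uniformly in $l$.*

*(a) $X_k(\mathcal SF)\lessapprox\|P\|_{L^2H^1}$.*

*(b) Suppose that $P=H(t)f(y)$, where $|H|\le1$ and $|H'|\le\Lambda/T$ on $[0,T]$, and $|\hat f|\lessapprox\langle\xi\rangle^{-2}$. Then, up to an error $\lessapprox\nu^{3\delta}T^{1/2}$ in $Y_k$, the stream function of $\mathcal SF$ is*
$$0\quad\text{if }j=1,\qquad\qquad-\frac{\pi f(0)}{kl}H\Big(\frac{kt}l\Big)e^{-k|y|}\quad\text{if }j=-1.$$

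*Proof.* Since $e^{-k/4}\le\nu$, Lemma 3.2(b) reduces both claims to $\mathbb T\times\mathbb R$. There $\tilde F(t,\eta)=\hat P(t,\eta-lt)$. By Cauchy–Schwarz,
$$\sup_t|\tilde w(t,\eta)|^2\lesssim\int\langle\eta-lt\rangle^2|\hat P(t,\eta-lt)|^2dt.$$
Integrating in $\eta$ and using (3.3)–(3.4) proves (a).

In case (b),
$$\hat w(t,\xi)=\int_{t_0}^t\exp\Big(-\nu\int_{t'}^t\big(k^2+(\xi+kt-kt'')^2\big)dt''\Big)H(t')\,\hat f(\xi+kt-lt')\,dt'.$$
Thus $|\hat w|\lessapprox1$, and the region where $t\le T^{3/4}$ or $|\xi|\ge T^{1/2}$ contributes $\lessapprox T^{3/8}$ to $Y_k$.

Outside that region, the exponential differs from $1$ by $\lessapprox\nu^{3\delta}$. Discarding $|\xi+kt-lt'|\ge T^{1/2}$ costs $\lessapprox T^{-1/2}$. The remaining times satisfy $t'=kt/l+O(T^{1/2})$. They lie beyond $t$ if $j=1$, and inside $[t_0,t]$ if $j=-1$. So, up to an error $\lessapprox\nu^{3\delta}$, $\hat w$ equals $0$ in the first case and $2\pi f(0)H(kt/l)/l$ in the second. Finally, $\Delta_k^{-1}$ sends the Dirac mass at $0$ to $-e^{-k|y|}/(2k)$. ∎

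### 4.2 The first variations

We decompose $\omega^\pm=\omega_{h^\pm}$ as
$$\omega^\pm=\omega^\pm_{\rm int}+\omega^\pm_{\rm BL}+\omega^\pm_{\rm cor}+\omega^\pm_{\rm re}.$$
The first three terms will have modes near $m$. The term $\omega^\pm_{\rm int}$ is the sum of the waves constructed in Steps 1 and 3.

**Step 1: free evolution.** Apply Lemma 4.1 with $F=0$ and datum $h^\pm$. The resulting free wave has a central part of size $\preceq1$, and a part near $y=\pm\ell$. Near $\pm\ell$ we have $\mathcal P=-\nu\Delta$. So the latter part equals $e^{-im(t-t_0)y}h^\pm$ plus a free wave of size $\nu^{3\delta}$.

All moments vanish at $t_0$, and integration by parts in $y$ shows that they are transients. Let $c_\sharp^\pm$ be the moment $\mathfrak m^\pm$ of the part near $\pm\ell$. It has size $E^{1-\ell}e^{md}$. All other contributions to the moments are $\preceq E$. The same bounds hold with $\preceq$ in $H^1_t$.

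With $\mathsf y=1\mp y$, the leading term contributes to $\int_{t_0}^\infty e^{\pm imt}c^\pm_\sharp\,dt$ the amount
$$\frac{\pm ie^{\pm imt_0}}m\int\frac{e^{-m\mathsf y}}{\mathsf y}\Delta_mb(y\mp\ell)\,dy=\frac{\pm ie^{\pm imt_0}}m\int b(y\mp\ell)\,e^{-m\mathsf y}\Big(\frac{2m}{\mathsf y^2}+\frac2{\mathsf y^3}\Big)dy.$$
The last integrand is nonnegative. The remaining contributions to the integral over $[t_0,2T]$ are smaller by a factor $\lessapprox\nu^{3\delta}e^{2md}$. Therefore
$$\Big|\int_{t_0}^{2T}e^{\pm imt}c_\sharp^\pm\,dt\Big|\gtrsim E^{1-\ell}e^{-md}.\tag{4.2}$$

**Step 2: boundary layers.** Let $\omega^\pm_{\rm BL}$ be the sum, over both walls and all modes, of the correctors $-\mathcal Wc$ for these moments. By (2.1), up to a negligible error, $-\mathcal W^\pm c$ induces in $|y|\le1/2$ the stream function
$$\frac1{2k}e^{ikx}e^{-k(1\mp y)}\mathcal R^\pm c.\tag{4.3}$$

If $c$ is a transient of size $1$, then
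$$\partial_t^{-a}c=\frac{t^{a-1}}{\Gamma(a)}\int_{t_0}^{2T}c\,dt'+\text{a symbol of size }t^{a-2}+\text{a transient}.$$
To see this, split the defining integral with a smooth cutoff in $t'/t$ that equals $1$ for $t'\le t/4$ and $0$ for $t'\ge t/2$. Hence (4.3) is a free transient plus a bound wave of speed $\pm1$.

The bound wave generated by $c_\sharp^\pm$ is
$$\Psi^\pm=a^\pm(t)\,e^{\pm my}e^{im(x\mp t)}.$$
All the other bound waves have size $\preceq E^2$ in $|y|\le2d$. Put
$$\mathsf a=\nu^{1/2}E^{2-\ell}e^{3md},\qquad\mathsf a^\pm=E\Big(\frac\nu\pi\Big)^{1/2}\int_{t_0}^{2T}e^{\pm imt}c^\pm_\sharp\,dt,\qquad M=\mathsf a\,t^{-1/2}.$$
By (3.1), in $|y|\le2d$ the wave $\Psi^\pm$ has size $M$, and
$$\Psi^\pm=\mathsf a^\pm t^{-1/2}e^{\pm my}e^{im(x\mp t)}+\text{terms of sizes }\nu^\delta M\text{ and }M/t.\tag{4.4}$$
By (4.2) and the choice of $d$,
$$\nu^{\delta/4}\mathsf a^2\le|\mathsf a^+\mathsf a^-|\lessapprox\mathsf a^2.\tag{4.5}$$

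**Step 3: effect on the background.** The brackets of the fields (4.3) with $\bar\omega$ are sums of waves of speeds $1$ and $-1$, of size $\preceq E^{2-\ell}$. We cancel them by Lemma 4.1, with zero datum.

For $\Psi^\pm$ we write the leading term explicitly. Let $\Theta^\pm=D^{-1}\Psi^\pm$. Since $D$ is a derivation of the bracket,
$$\mathcal L\{\Theta^\pm,\bar\omega\}=\{\Psi^\pm,\bar\omega\}+\{\Theta^\pm,D\bar\omega\}+\mathcal P\{\Theta^\pm,\bar\omega\}.$$
By Proposition 2.2 and (4.1), the last two terms have size $\nu^{3\delta}\epsilon M$. We apply Lemma 4.1 to them and to the initial value. The bound wave generated by $\Psi^\pm$ is then
$$\beta^\pm=-\{\Theta^\pm,\bar\omega\}+\text{a wave of size }\nu^{3\delta}\epsilon M,\tag{4.6}$$
with index $l=m$ and speed $\pm1$. The other bound terms of $\omega^\pm_{\rm int}$ have size $\preceq E^2$.

**Step 4: remainders.** The moments of $\omega^\pm_{\rm int}+\omega^\pm_{\rm BL}$ come from Step 3 and from the effect of each corrector on the opposite wall. They are $\preceq E^{3-\ell}$ in $H^1_t$. Cancel them by a solution $\omega^\pm_{\rm cor}$ of $Lg=0$ with zero datum. By Lemma 3.8, in $|y|\le1-2d$ its vorticity is negligible and its velocity is $\preceq E^{4-\ell-|y|}$.

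The remainder $\omega^\pm_{\rm re}$ is the response to a source of size $\preceq E^{4-\ell}$ with modes near $m$. It is regular by Lemma 3.6. Proposition 3.7 gives
$$X_k(\omega^\pm_{\rm re})\preceq E^{4-\ell}W(k-m)+\text{negligible}\qquad(k\ge3m/4).\tag{4.7}$$

### 4.3 The resonant source

Let $Q=\{\psi^+,\omega^-\}+\{\psi^-,\omega^+\}$, so that $\mathcal B(h^+,h^-)$ is the response to $-Q$. Put $\mathcal D_*=\epsilon\mathsf a^2T^{1/2}$. Call a source *harmless* if its response satisfies
$$Y_{K-n}\lessapprox\nu^\delta\mathcal D_*R^n.$$
We have $\mathcal D_*\ge\nu^2E^{4-2\ell}$ and $E^\ell\le\nu^{A\ell}$. We fix $A$ so large that each of the finitely many bounds "$\preceq E^{4-\ell}$" below implies a bound by $\nu^\delta\mathcal D_*$.

Negligible sources are harmless. So are the following.

- **(H1)** Regular sources of polynomial size with $Z_k(\mathcal SF)\lessapprox\nu^\delta\mathcal D_*W(k-K)+\text{negligible}$ for $k\ge K-2n$. This includes regular sources with modes near $K$ and $\mathcal N(F)\preceq E^{4-\ell}$.
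- **(H2)** Sources with modes near $K$, supported in $|y|\ge a\ge\ell/2$, with $e^{-Ka}\mathcal N(F)\preceq E^{4-\ell}$.
- **(H3)** Sources $\mathcal Lw$, where $w$ has modes near $K$, vanishes at $t_0$, and has moments $\preceq E^{2-\ell}$ in $H^1_t$.

Criterion (H1) follows from Lemma 3.6 and Proposition 3.7. Lemma 3.8 reduces (H2) and (H3) to (H1), because a function with modes near $K$ has no mode $K-n$.

**Lemma 4.3.** *Up to a harmless source, $-Q$ equals*
$$F^-=K\epsilon\,\mathsf a^+\mathsf a^-\,q(y)\,b(y)\,e^{iKx-iz},\qquad q(y)=\frac{2m}{1-y}+\frac1{(1-y)^2}.$$

*Proof.* We go through the terms of $Q$.

*Terms containing $\omega^\pm_{\rm re}$.* Use (2.3) and (4.7), with $k\ge K-2n$. Products in which one index exceeds $9m/8$ are negligible, by (3.9). In the other $O(\Lambda)$ products, both indices are at least $3m/4$. Hence $\mathcal N_k\preceq E^{4-\ell}W(k-K)+\text{negligible}$, and (H1) applies. All the remaining terms have modes near $K$.

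*Terms near the walls.* Cut off the flux $G$ to $|y|\ge1-3d$, with the cutoff equal to $1$ for $|y|\ge1-2d$. Near each wall, one first variation has velocity and vorticity $\preceq E^{1-\ell}$, and the other has both $\preceq E$. So $\mathcal N\preceq E^{2-\ell}$, and (H2) applies. In the remaining terms, the vorticity may be replaced by $\omega^\pm_{\rm int}$.

*Terms containing the velocity of $\omega^\pm_{\rm cor}$.* These are $\preceq E^{4-\ell}$ in the center and $\preceq E^{4-2\ell}$ near $y=\mp\ell$. Criteria (H1) and (H2) apply.

What is left consists of brackets of waves.

*Brackets in which a factor is free, or both factors have the same speed.* Their sum is a sum of two waves, of speeds $1$ and $-1$ and size $\preceq1$. By Lemma 4.1 it equals $\mathcal Lw$ up to a negligible error, with $w(t_0)=0$.

The central part of $w$ has moments $\preceq E^2$. Near $y=\pm\ell$ the source is $\preceq E^\ell$, because the velocity there is generated at a distance at least $\ell-3d$. In that region $\mathcal L=L$, so the energy estimate gives $\|w\|_{L^\infty L^2}\preceq E^\ell$. This part of $w$ has moments $\preceq E^\ell E^{2-2\ell}$. The equation gives the same bounds for the time derivatives of the moments. So (H3) applies.

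*Brackets of bound waves of opposite speeds.* These occur only in the center. They are $\preceq E^2E^{2-\ell}$, hence harmless, except for
$$Q_*=\{\Psi^++\Delta^{-1}\beta^+,\beta^-\}+\{\Psi^-+\Delta^{-1}\beta^-,\beta^+\}.$$
This is a wave of speed $0$ and index $l=K$. Write $\equiv$ for equality up to such waves of sizes $\nu^\delta\epsilon\mathsf a^2$ and $\epsilon\mathsf a^2/t$. These are harmless by Lemma 4.2(a) and (H1).

By (4.6), $\beta^\pm$ has size $\epsilon tM$, and $\Delta^{-1}\beta^\pm$ is a sum of terms of sizes $\epsilon M/t$ and $\nu^{3\delta}\epsilon M$. Since $tM^2=\mathsf a^2$ and $\epsilon t\lessapprox1$,
$$-Q_*\equiv\{\Psi^+,\{\Theta^-,\bar\omega\}\}+\{\Psi^-,\{\Theta^+,\bar\omega\}\}.$$
Put $w_*=\{\Theta^+,\{\Theta^-,\bar\omega\}\}$ and $\mathcal H=\{\Theta^+,\Psi^-\}$. By the Jacobi identity, the right side equals
$$Dw_*-\{\mathcal H,\bar\omega\}-\{\Theta^+,\{\Theta^-,D\bar\omega\}\}.$$
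The last term has size $\nu^{3\delta}\epsilon\mathsf a^2$. So does $\mathcal Pw_*$, by (4.1). Also $\mathcal L(e^{t_0-t}w_*)\equiv0$. Therefore
$$-Q_*\equiv\mathcal L\big((1-e^{t_0-t})w_*\big)-\{\mathcal H,\bar\omega\},$$
and the first term is harmless by (H3).

To leading order, $\Theta^+=\Psi^+/(im(y-1))$, and a direct computation gives
$$\Big\{\frac{\Psi^+}{im(y-1)},\Psi^-\Big\}=q(y)\,\Psi^+\Psi^-.$$
By (4.4) we may replace $\mathcal H$ by $\mathsf a^+\mathsf a^-t^{-1}q(y)e^{iKx}$. The leading part of $\partial_y\bar\omega$ is $i\epsilon tb(e^{-iz}-e^{iz})$. Hence $-\{\mathcal H,\bar\omega\}\equiv F^--F^+$, where $F^+$ is $F^-$ with $e^{-iz}$ replaced by $e^{iz}$.

By Lemma 4.2, $\mathcal SF^+$ has $X\lessapprox\mathcal D_*$ and $Y\lessapprox\nu^{3\delta}\mathcal D_*$. So $F^+$ is harmless by (H1). ∎

### 4.4 The cascade

*Proof of Proposition 2.3.* Let $g$ be the response to $F^-$, with stream function $\psi$. Lemma 4.2(a) and Proposition 3.7, with $n'=2n$, give
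$$Z_k(g)\lessapprox\mathcal D_*W(k-K)+\text{negligible}\qquad(k\ge K-2n).$$
Insert this into (3.6), as in the derivation of (3.11). For $|k-K|\le n$ we get
$$Y_k\big(g-\mathcal SF^--\mathcal K^-\psi_{k+1}\big)\lessapprox\nu^{1/90}\mathcal D_*R^{K-k}.\tag{4.8}$$

Define $\Phi_k=0$ for $k\ge K$. For $K-n\le k<K$, let $\Phi_k=\phi_k(t/T)^{K-1-k}e^{-k|y|}$, where
$$\phi_{K-1}=-\frac{\pi(2m+1)}{K-1}\,\epsilon\,\mathsf a^+\mathsf a^-,\qquad\phi_{l-1}=-\frac{\pi\epsilon T}{l-1}\Big(\frac{l-1}l\Big)^{K-l}\phi_l.$$
Since $\epsilon T=\rho K$ and $n\le K/20$,
$$\rho\le|\phi_{l-1}/\phi_l|\le2\pi\rho\le R.\tag{4.9}$$

By Lemma 4.2(b), $\Phi_{K-1}$ is the stream function of $\mathcal SF^-$, up to an error $\lessapprox\nu^{3\delta}\mathcal D_*$ in $Y_{K-1}$. Next,
$$-\{\Phi_le^{ilx},\epsilon e_\nu be^{-iz}\}=\epsilon\big(lt\,b\,\Phi_l+(e_\nu-1)\,lt\,b\,\Phi_l-ie_\nu(l\,b'\Phi_l+b\,\partial_y\Phi_l)\big)e^{ilx-iz}.$$
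Apply Lemma 4.2(b) to the first term and Lemma 4.2(a) to the second. For the third, use (3.4) and Lemma 3.2(b). This shows that $\Phi_{l-1}$ is the stream function of $\mathcal K^-\Phi_l$, up to an error in $Y_{l-1}$ that is
$$\lessapprox\nu^{3\delta}|\phi_l|T^{1/2}\lessapprox\nu^{3\delta}\mathcal D_*R^{K-l},$$
uniformly in $l$.

Put $\mathsf d_k=Y_k(\psi_k-\Phi_k)$. By (4.8) and case 1 of Lemma 3.3,
$$\mathsf d_k\le\tfrac R4\,\mathsf d_{k+1}+\nu^\delta\mathcal D_*R^{K-k}\qquad(|k-K|\le n).$$
Since $\mathsf d_{K+n}$ is negligible, it follows that $\mathsf d_{K-n}\le2\nu^\delta\mathcal D_*R^n$.

On the other hand, (4.5) and (4.9) give $Y_{K-n}(\Phi_{K-n})\ge\nu^{\delta/2}\mathcal D_*\rho^n$. Choose $\theta$ with $\theta\log(32C_0)\le\delta/4$, so that $R^n\lesssim\nu^{-\delta/4}\rho^n$. Then $\Phi_{K-n}$ dominates both $\mathsf d_{K-n}$ and the harmless terms of Lemma 4.3. We conclude that
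$$Y_{K-n}(\mathcal B(h^+,h^-))\ge\nu^\delta\mathcal D_*\rho^n\ge\nu^{\,4A+3-\theta\log\rho}.\qquad∎$$

## 5. Nonlinear Estimates

*Proof of Proposition 2.4.* For complex $\alpha$ with $|\alpha|\le2$, write the solution of the complexified equations as $\bar\omega+g_\alpha$. Then
$$\mathcal Lg_\alpha=-\{\psi_\alpha,g_\alpha\}-\mathcal E,\qquad g_\alpha(t_0)=\alpha\nu^{N'}h.\tag{5.1}$$
We use the standard local theory at fixed $\nu$. Strong solutions continue as long as the velocity is bounded, hence as long as $X$ is bounded. The set of $\alpha$ for which the solution exists on a given closed interval is open, and $g_\alpha$ is holomorphic in $\alpha$ there.

**Step 1: the value $\alpha=0$.** By (3.9), (2.3) and a contraction argument, $X(g_\alpha)$ is negligible at $\alpha=0$. This is the last claim of the proposition. Differentiating (5.1) twice and using (3.9) again gives
$$\partial_\alpha^2g_\alpha|_{\alpha=0}=\nu^{2N'}\mathcal B(h,h)+\text{negligible}.\tag{5.2}$$

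**Step 2: one time step.** Put $\vartheta=\nu^{1/2+2\delta}$. If $N_0$ is large, the second bound in (3.9) and a contraction argument give $X^{(1)}(g_\alpha)\le\nu^{N'/2}\le\nu$ for all $|\alpha|\le2$.

In (3.6), let $g^1$ be the sum of the contribution of the datum, $-\mathcal S\mathcal E$ and $\mathcal K''g_\alpha$. By Lemma 3.4, $X(g^1)\le\nu$ if $N_0$ is large. The remaining term is $e=\mathcal K'g_\alpha-\mathcal S\{\psi_\alpha,g_\alpha\}$. By (2.3), it satisfies the hypothesis of Lemma 3.5 as long as $X(g_\alpha)\le\nu^{1/2+\delta}$.

So (3.7) and a continuity argument give
$$X^{(j)}(g_\alpha)\le\vartheta\quad\Longrightarrow\quad g_\alpha\text{ exists up to }\tau_{j+1}\text{ and }X^{(j+1)}(g_\alpha)\le\Lambda^4\vartheta.\tag{5.3}$$

**Step 3: real $\alpha$.** Let $\alpha\in[-1,1]$. For $t\ge\tau_1$ we have (2.5) and $|\bar u^{(2)}|\lessapprox\epsilon^3$. For $t\le\tau_1$ we have Step 2. So the vertical velocity of $g_\alpha$ is $O(\nu^{1/2+4\delta})$ in $L^2L^2(|y|<r)$. By (3.8) and a continuity argument,
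$$X(g_\alpha)\le\nu^\delta\vartheta\qquad(-1\le\alpha\le1).\tag{5.4}$$

**Step 4: interpolation.** Put $\alpha=\cos\zeta$. Suppose that $X^{(j)}\le\vartheta$ in the strip $|\operatorname{Im}\zeta|\le\varrho_j$. This holds for $j=1$ with $\varrho_1=1$.

By (5.3), $g_\alpha$ is holomorphic in that strip for the norm $X^{(j+1)}$, and is bounded there by $\Lambda^4\vartheta$. On the real axis it is bounded by $\nu^\delta\vartheta$. For $0\le a\le1$, the three-lines theorem gives
$$X^{(j+1)}\le\Lambda^{4a}\nu^{\delta(1-a)}\vartheta\qquad\text{on }|\operatorname{Im}\zeta|=a\varrho_j.$$
Hence $X^{(j+1)}\le\vartheta$ in the strip of half-width
$$\varrho_{j+1}=\varrho_j\Big(1+\frac{4\log\Lambda}{\delta\Lambda}\Big)^{-1}.$$

After $O(\Lambda)$ steps we reach time $T$ with $\varrho\ge\Lambda^{-C}$. The image of the final strip contains the disc $|\alpha|\le\varrho$. Cauchy's estimate gives $X(\partial_\alpha^2g_\alpha|_{\alpha=0})\lessapprox\vartheta$, and (5.2) completes the proof. ∎

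## Appendix A. Construction of the Background Flow

*Proof of Proposition 2.2.* We work on $\mathbb T\times\mathbb R$ in the variables $(t,z,y)$. There $D=\partial_t$, the bracket keeps its form, and $\Delta=\partial_z^2+(\partial_y-t\partial_z)^2$. Define
$$f^{(0)}=2\epsilon b\cos z,\qquad f^{(i+1)}=f^{(0)}+\int_{t_0}^t\big(\nu\Delta f^{(i)}-\{\Delta^{-1}f^{(i)},f^{(i)}\}\big)\,dt'.$$
Each iterate is real, has finitely many modes and zero mean, and is supported in $|y|\le d$. The velocity of its zero mode is defined as $-\int_{-\infty}^yf_0$, and is supported in the same strip.

Use the seminorms
$$|f|_p=\sup_{t_0\le t\le2T}\ \sum_{i\le p}\sum_k\int e^{|\eta|^{s_1}}\langle k,\eta\rangle^p\,|(t\partial_t)^i\hat f_k(t,\eta)|\,d\eta.$$
They satisfy product estimates. As in (W1), $|t^2\Delta^{-1}(f-f_0)|_p\lesssim|f-f_0|_{p'}$ for some $p'=p'(p)$.

Put $\|f\|_p=|f-f_0|_p+T^{1/2}|f_0|_p$. The velocity of the zero mode contributes only to nonzero modes of the bracket. Therefore
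$$\Big\|\int_{t_0}^t\nu\Delta f\Big\|_p\lesssim\nu^{3\delta}\|f\|_{p'},\qquad\Big\|\int_{t_0}^t\{\Delta^{-1}f,f'\}\Big\|_p\lesssim T^{1/2}\|f\|_{p'}\|f'\|_{p'}.$$
Since $\epsilon T^{1/2}\le\nu^{3\delta}$, induction gives $\|f^{(i+1)}-f^{(i)}\|_p\lesssim_{i,p}\epsilon\nu^{3\delta(i+1)}$. It also gives $|f_0^{(i)}|_p\lesssim\epsilon^2$.

Let $f=f^{(i)}$ with $i$ large. Its residual is negligible, so the equation shows that
$$Df=O(\nu t^2\epsilon+\epsilon^2t^{-2}+\epsilon^3),\qquad(\partial_t-\nu t^2\partial_z^2)(f-\omega^\sharp)=O(\nu t\epsilon+\epsilon^2t^{-2}+\epsilon^3),$$
in the sense of symbols. Integrating the second relation shows that $f-\omega^\sharp$ has size $\epsilon^2$. So $f$ satisfies the bounds in item 3.

It remains to localize the velocity. Let $\chi$ be a Gevrey cutoff of order $1/s_2$, equal to $1$ on $[-d,d]$ and supported in $(-2d,2d)$. For $k\ne0$ put $\bar\psi_k=\chi\,(\Delta^{-1}f)_k$, and keep the zero mode unchanged.

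In the original variables, for $\pm y\ge d$, the $k$-th mode of $\Delta^{-1}f$ equals
$$-\frac{e^{-|k||y|}}{2|k|}\int\chi(y')\,e^{\pm|k|y'}f_k(t,y')\,e^{-ikty'}dy'.$$
By the bounds on $|f|_p$, this function and each of its derivatives is $O(t^Ce^{-t^{s_1}})$. That is negligible for $t\ge t_0$, because $t_0^{s_1}/\Lambda\to\infty$. Thus $\bar\omega-f$ is negligible with all its derivatives, which gives items 2 and 3. For the zero mode, note that the residual of the momentum equation is a compactly supported primitive of $-\mathcal E_0$.

Finally, $\|\bar u(t_0)\|_{\mathcal G}\lessapprox\epsilon e^{\lambda t_0^s}$ and $t_0^s/\Lambda\to0$. This gives item 1. ∎
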